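# The Komlós–Major–Tusnády theorem under a spectral gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove strong Gaussian approximation with the optimal error $O(\log n)$ for vector-valued, possibly non-stationary sequences satisfying the analytic form of the Nagaev–Guivarc'h spectral hypothesis. No regeneration, irreducibility or non-lattice condition is used. This proves the conjecture of Cuny, Dedecker, Korepanov and Merlevède on maps with exponential return-time tails, which was open even for the doubling map. It also gives the rate $O(\log n)$ for products of random matrices, and $O(\log \operatorname{Var}S_n)$ for inhomogeneous chains with no assumption on the growth of the variance. For numerical approximations of contractive Markov processes with arbitrary vanishing step sizes, we describe time integrals of bounded Hölder functions up to an error $O(\log t)$, and find the sharp polynomial step-size threshold for the law of the iterated logarithm.

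## 1. Introduction

### 1.1 Previous results

Chen, Chen and Hong [CCH] asked whether a numerical scheme reproduces the almost sure fluctuations of the time averages of an ergodic Markov process. They proved the law of the iterated logarithm (LIL) for decreasing steps satisfying, among other conditions, $\sum\tau_k^{1+a}<\infty$. Here $a$ is the strong order of the scheme times the Hölder exponent of the observable.

The most precise answer to such a question is a coupling with Brownian motion. For independent summands with exponential moments the optimal error is $O(\log n)$. This is due to Komlós, Major and Tusnády [KMT], with extensions by Sakhanenko [Sak] and Zaitsev [Z]. Under dependence this rate was known for regenerative processes, such as bounded functionals of geometrically ergodic Harris chains [MR, BS].

Contractive Markov processes and chaotic maps have no such regeneration in general. Following Berkes, Liu and Wu [BLW] and Korepanov [Ko], the best rates I know of are these.

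| Setting | Best known error |
|---|---|
| Doubling map and Young towers with exponential tails, scalar Hölder observables | $O(\log^2n)$ [CDKM] |
| Exponentially contracting chains, bounded scalar observables | $O(\log^2n)$ [CDM] |
| Random matrix products with an exponential moment | $O(\log^3n)$, or $O(\log^2n)$ for compact support [CDM] |
| Vector observables, by the spectral method (under weaker hypotheses than ours) | $o(n^{1/4+\varepsilon})$ [G2] |
| Vector functionals of Bernoulli shifts with $p$ moments | $o(n^{1/p})$ in probability [KW] |
| Sequential expanding maps, with $V_n=\operatorname{Var}S_n$ | $o(V_n^{1/4+\varepsilon})$ [DH] |

It is conjectured in [CDKM, §1] that the true rate in the first line is $O(\log n)$.

### 1.2 The general theorems

Let $X_1,\dots,X_n$ be $\mathbb R^d$-valued and adapted to a filtration $(\mathcal F_k)_{0\le k\le n}$. Put $S_k=X_1+\dots+X_k$, and write $z\cdot w=\sum z_jw_j$ on $\mathbb C^d$. Fix $M\ge2$.

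**Condition (S).** There are complex normed spaces $\mathcal B_k\subset L^1(\mathcal F_k)$ such that:

- **(S1)** $1\in\mathcal B_k$, $\|1\|\le M$, and $\mathbb E|g|\le\|g\|$ for $g\in\mathcal B_k$.
- **(S2)** For $z\in\mathbb C^d$ with $|z|\le1/M$ and $g\in\mathcal B_k$, the variable $e^{z\cdot X_k}g$ is integrable. The operator $\mathcal L_{k,z}g=\mathbb E[e^{z\cdot X_k}g\mid\mathcal F_{k-1}]$ maps $\mathcal B_k$ to $\mathcal B_{k-1}$, and $\|\mathcal L_{k,z}-\mathcal L_{k,0}\|\le M|z|$.
- **(S3)** $\|\mathbb E[g\mid\mathcal F_j]-\mathbb Eg\|_{\mathcal B_j}\le Me^{-(k-j)/M}\|g\|_{\mathcal B_k}$ for $j<k$.

**Condition (V).** There are symmetric matrices $M^{-1}I\le\Gamma_k\le MI$ such that
$$\Big\|\operatorname{Cov}(S_b-S_a)-\sum_{a<k\le b}\Gamma_k\Big\|\le M\qquad\text{for all }a<b.$$

An infinite sequence satisfies (S) *forwards* if the above holds for all indices. It satisfies (S) *backwards* if there are decreasing $\sigma$-fields $\mathcal F_k$ and spaces $\mathcal B_k$ such that each $(X_n,\dots,X_1)$ satisfies (S) with respect to $(\mathcal F_n,\dots,\mathcal F_0)$ and $(\mathcal B_n,\dots,\mathcal B_0)$. The first case covers Markov chains and the second covers non-invertible maps. All Gaussian variables below are defined on an extension of the probability space.

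**Theorem A.** Assume (S) and (V), with $n\ge2$. There are independent $G_k\sim N(0,\Gamma_k)$ such that
$$\mathbb E\exp\Big(\lambda\max_{k\le n}\big|S_k-\mathbb ES_k-(G_1+\dots+G_k)\big|\Big)\le C\sqrt n,$$
where $C,\lambda>0$ depend only on $d$ and $M$.

**Theorem B.** Let an infinite sequence satisfy (V), and (S) forwards or backwards. There are independent $G_k\sim N(0,\Gamma_k)$ such that
$$S_n=\mathbb ES_n+G_1+\dots+G_n+O(\log n)\quad\text{a.s.}$$

This rate is optimal for *every* bounded sequence satisfying the hypotheses. Indeed, let $d=1$ and $|X_k-\mathbb EX_k|\le K$, and cut $[1,n]$ into windows of length $\ell=\lfloor\varepsilon\log n\rfloor$. For small $\varepsilon$, each Gaussian window sum exceeds $2K\ell$ with probability at least $cn^{-1/2}$. By independence and Borel–Cantelli, some window does so for all large $n$. The maximal error of any coupling is then at least $K\ell/2$.

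For bounded scalar sequences, (V) can be dropped.

**Theorem C.** Let $d=1$ and assume (S) forwards or backwards. Suppose $|X_k|\le M$ and $\|g\|_\infty\le\|g\|$ on each $\mathcal B_k$. If $V_n=\operatorname{Var}S_n\to\infty$, there is a standard Brownian motion $B$ with
$$S_n=\mathbb ES_n+B(V_n)+O(\log V_n)\quad\text{a.s.}$$

This covers uniformly bounded functionals $f_k(Y_{k-1},Y_k)$ of an inhomogeneous Markov chain whose Dobrushin coefficients are bounded away from $1$: take $\mathcal B_k=L^\infty(\sigma(Y_k))$. It also covers the sequential expanding maps of [DH] under their equivariant measures. There (S3) is the sequential Ruelle–Perron–Frobenius theorem of that paper.

### 1.3 Consequences

**Theorem D.**

1. Let $T$ be a nonuniformly expanding map in the sense of [CDKM], with exponential return-time tails and physical measure $\mu$. Let $\varphi$ be Hölder and $\mathbb R^d$-valued. There is a Brownian motion $B$, with possibly singular covariance, such that
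$$\sum_{k<n}\varphi\circ T^k=n\mu(\varphi)+B(n)+O(\log n)\quad\text{a.s.}$$
2. Let $A_k$ be i.i.d. invertible matrices whose law is strongly irreducible and proximal and has an exponential moment. Let $\lambda_1$ be the top Lyapunov exponent. For each $x\neq0$,
$$\log|A_n\cdots A_1x|=n\lambda_1+\sigma B(n)+O(\log n)\quad\text{a.s.},$$
where $\sigma^2$ is the asymptotic variance and $B$ is a standard Brownian motion.

Part 1 with $d=1$ is the conjecture of [CDKM].

We now return to [CCH]. Let $Y(t)$ be a time-homogeneous Markov process with right-continuous paths in a separable Banach space. Let $\bar Y_n$ be an inhomogeneous Markov chain approximating it at the times $t_n=\tau_1+\dots+\tau_n$, where $0<\tau_n\le1$, $\tau_n\to0$ and $t_n\to\infty$. Both start at the same fixed point. Write $\bar Y^x_{j,n}$ for the chain started from $x$ at index $j$. Assume:

- **(N1)** $Y^0(t)$ and $\bar Y^0_{j,n}$ are uniformly bounded in $L^2$.
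- **(N2)** For some $\alpha>0$, trajectories from any two points $x,y$ can be coupled so that
$$\|Y^x(t)-Y^y(t)\|_2\le Ce^{-\alpha t}|x-y|,\qquad\|\bar Y^x_{j,n}-\bar Y^y_{j,n}\|_2\le Ce^{-\alpha(t_n-t_j)}|x-y|.$$
- **(N3)** $Y$ and $\bar Y$ can be coupled so that $\sup_{t_{n-1}\le t\le t_n}\mathbb E[1\wedge|\bar Y_n-Y(t)|]\to0$.

Conditions (N1) and (N2) are of the form verified in [CCH] for SODE and SPDE schemes. Condition (N3) is a qualitative version of their strong error assumption. By contraction, $Y$ has a unique invariant law $\mu$, with finite second moment.

**Theorem E.** Let $f$ be bounded and Hölder, and put
$$I(t)=\int_0^t(f(Y(s))-\mu(f))\,ds,\qquad A_n=\sum_{k\le n}\tau_k(f(\bar Y_k)-\mu(f)).$$
The limit $v^2=\lim\operatorname{Var}I(t)/t$ exists. Assume $v>0$.

1. There are standard Brownian motions $B,B'$ such that, almost surely,
$$I(t)=vB(t)+O(\log t),\qquad A_n=\mathbb EA_n+B'(\operatorname{Var}A_n)+O(\log t_n).$$
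Moreover $\operatorname{Var}A_n\sim v^2t_n$.
2. If $\mathbb EA_n/\sqrt{2t_n\log\log t_n}\to b\in[-\infty,\infty]$, then $A_n/\sqrt{2t_n\log\log t_n}$ has a.s. limit superior $b+v$ and limit inferior $b-v$.
3. Suppose $|\mathbb Ef(\bar Y_k)-\mathbb Ef(Y(t_k))|\le C\tau_k^a$ with $a>0$, and $\tau_k=k^{-\theta}$. Then $b=0$ whenever $1/(1+2a)\le\theta\le1$. For the Euler scheme ($a=1$) the threshold $1/3$ cannot be lowered.

The summability condition of [CCH] requires $\theta>1/(1+a)$. The value $1/3$ is also the threshold in the central limit theorem of Lamberton and Pagès [LP]. Theorem E does not formally contain the theorem of [CCH], which allows slower contraction and polynomially growing $f$. A logarithmic error cannot be expected in that generality.

### 1.4 The idea

Take blocks of length $m\asymp\log n$, and add independent Gaussian noises of variance $\asymp m$ to the *partial sums* at the block ends. These noises do not accumulate, so they cost only $O(\log n)$. Yet they damp high frequencies by a factor $e^{-cm}$, which is an arbitrarily large negative power of $n$.

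The spectral hypothesis controls the low frequencies. It shows that the last two noisy partial sums equal the preceding one plus an *independent* vector, up to $e^{-cm}$ in total variation. The preceding partial sum comes out with its own noise attached, so the step can be repeated. This leaves independent, strongly log-concave increments, for which the dyadic scheme is simple.

Several ingredients have precedents. Adding noise to discard high frequencies appears in [G2], where the noise is added to block sums and accumulates. The dyadic scheme is that of [KMT], and classes of analytic cumulant functions are central in [Z]. Lemma 4.1 is an elementary version of the sequential perturbation theory of [HK, DH].

**Conventions.** The constants $C,c>0$ depend only on the fixed parameters. We write $\hat p(t)=\int e^{it\cdot y}p(y)\,dy$ and $d_{TV}(P,Q)=\sup_A|P(A)-Q(A)|$. We use maximal couplings and the gluing of couplings on Polish spaces without comment.

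For probability densities $p,p'$ on $\mathbb R^D$, integrable $q,q'$ and $\rho>0$, Fourier inversion gives
$$d_{TV}(p,p')=\int(p-p')_+\le\int_{|y|>\rho}p+\|p-q\|_1+\|p'-q'\|_1+C\rho^D\|\hat q-\hat q'\|_1.\tag{1.1}$$

## 2. Laws with a prescribed cumulant function

Fix $D\ge1$ and $K\ge2$. Let $\mathcal A_D(N)$ be the set of holomorphic functions $\psi$ on $\{z\in\mathbb C^D:|z|<1/K\}$ that are real at real points and satisfy
$$\psi(0)=0,\qquad\nabla\psi(0)=0,\qquad|\psi|\le KN,\qquad\Sigma_\psi:=\nabla^2\psi(0)\ge K^{-1}NI.$$
Note that $\mathcal A_D(N_1)+\mathcal A_D(N_2)\subset\mathcal A_D(N_1+N_2)$. Such a $\psi$ need not be the cumulant function of a probability law. The next lemma shows that it is one up to an exponentially small error.

**Lemma 2.1.** There are $r,N_0>0$ and a smooth even $\chi:\mathbb R^D\to[0,1]$, equal to $1$ on $|t|\le r/2$ and supported in $|t|\le r$, with the following property. For $N\ge N_0$ and $\psi\in\mathcal A_D(N)$, there is a probability density
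$$\pi_\psi(y)\propto\exp\big(-\tfrac12y\cdot\Sigma_\psi^{-1}y-R_\psi(y)\big),$$
with $R_\psi$ smooth and compactly supported, such that:

- (a) $|\nabla R_\psi(y)|\le C(N^{-1}+N^{-2}|y|^2)$ and $\nabla^2R_\psi\ge-\frac12\Sigma_\psi^{-1}$;
- (b) $\pi_\psi(y)\le CN^{-D/2}e^{-c|y|^2/N}$;
- (c) $\|\pi_\psi-q_\psi\|_1\le Ce^{-cN}$, where $q_\psi$ is defined by $\hat q_\psi(t)=\chi(t)e^{\psi(it)}$;
- (d) $|e^{\psi(it)}|\le e^{-cN|t|^2}$ for real $|t|\le r$.

The function $\chi$ and all constants depend only on $D$ and $K$.

*Proof.* Put $f=\psi/N$ and $\Gamma=\nabla^2f(0)$. Cauchy's estimates bound the derivatives of $f$ of any fixed order on $|z|\le1/(2K)$. For complex $\theta$ and real $t$ with $|\theta|,|t|\le r\le1/(4K)$,
$$E(\theta,t):=f(\theta+it)-f(\theta)-it\cdot\nabla f(\theta)=-\tfrac12t\cdot\Gamma t+O(r|t|^2).$$
Take $r$ so small that the error term is at most $|t|^2/(4K)$ and $f$ is convex on the real ball of radius $r$. Then $\operatorname{Re}E\le-|t|^2/(4K)$, which gives (d).

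*Construction.* The function
$$A(\theta)=(N/2\pi)^{D/2}(\det\Gamma)^{1/2}\int\chi(t)e^{NE(\theta,t)}\,dt$$
is holomorphic for $|\theta|<r$ and real at real points. From $|e^w-1|\le|w|e^{|w|}$ we get $|A-1|\le Cr+Ce^{-cNr^2}$, with constants independent of $r$. Fix $r$, and then $N_0$, so that $|A-1|\le1/2$.

By the inverse function theorem, for $x$ in a fixed complex ball around $0$, the equation $\nabla f(\theta)=x$ has a holomorphic solution $\theta(x)=\Gamma^{-1}x+O(|x|^2)$ with $|\theta(x)|<r$. It is real for real $x$. Put
$$J(x)=x\cdot\theta(x)-f(\theta(x)),\qquad J_3(x)=J(x)-\tfrac12x\cdot\Gamma^{-1}x,\qquad a(x)=\log A(\theta(x)).$$
On a smaller fixed ball, $|\nabla^jJ_3|\le C|x|^{3-j}$ and $|\nabla^ja|\le C$ for $j\le2$.

Let $\beta$ be a smooth cutoff, equal to $1$ on the unit ball and supported in the ball of radius $2$. For real $y$, with $x=y/N$, define
$$R_\psi(y)=\beta(x/\varepsilon)\big(NJ_3(x)-a(x)\big).$$
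With $C$ independent of the small parameter $\varepsilon$,
$$|R_\psi|\le C\varepsilon\frac{|y|^2}N+C,\qquad|\nabla R_\psi|\le C|x|^2+\frac C{\varepsilon N},\qquad\|\nabla^2R_\psi\|\le\frac{C\varepsilon}N+\frac C{(\varepsilon N)^2}.$$
Fix $\varepsilon$ small and then enlarge $N_0$. Then (a) holds, and the bound in (b) holds for
$$\tilde\pi(y)=(2\pi)^{-D/2}(\det\Sigma_\psi)^{-1/2}\exp\big(-\tfrac12y\cdot\Sigma_\psi^{-1}y-R_\psi(y)\big).$$

*Comparison with $q_\psi$.* For real $x$ and real $|\theta|\le r$, let
$$F(\theta,x)=(2\pi)^{-D}\int\chi(t)\exp\big(N[f(\theta+it)-(\theta+it)\cdot x]\big)\,dt.$$
Then $F(0,x)=q_\psi(Nx)$ and $|F(\theta,x)|\le Ce^{N[f(\theta)-\theta\cdot x]}$. By the Cauchy–Riemann equations and integration by parts, $\nabla_\theta F$ is the same integral with $i\nabla\chi$ in place of $\chi$. Since $|t|\ge r/2$ on the support of $\nabla\chi$,
$$|\nabla_\theta F|\le Ce^{-cN}e^{N[f(\theta)-\theta\cdot x]}.$$
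If $f(\theta)\le\theta\cdot x$, convexity gives the same inequality along the segment $[0,\theta]$. In that case
$$|q_\psi(Nx)-F(\theta,x)|\le Ce^{-cN}.\tag{2.1}$$

For $|x|\le\varepsilon$, take $\theta=\theta(x)$. This is allowed because $J(x)\ge0$ by convexity. By construction $F(\theta(x),x)=\tilde\pi(Nx)$.

For $|x|>\varepsilon$, take $\theta=sx/|x|$, with a fixed $s>0$ so small that $f(\theta)\le s\varepsilon/2$. Then (2.1) gives $|q_\psi(Nx)|\le Ce^{-cN}$. Integrating by parts $2D+2$ times in the Fourier integral gives $|q_\psi(Nx)|\le C|x|^{-2D-2}$. The geometric mean of these two bounds is $Ce^{-cN}|x|^{-D-1}$.

Together with the Gaussian bound on $\tilde\pi$, this yields $\|\tilde\pi-q_\psi\|_1\le Ce^{-cN}$. Since $\int q_\psi=1$, normalizing $\tilde\pi$ proves (b) and (c). ∎

**Lemma 2.2.** Let $N$ be large.

1. If $\psi,\psi'\in\mathcal A_D(N)$, then $d_{TV}(\pi_\psi*\pi_{\psi'},\pi_{\psi+\psi'})\le Ce^{-cN}$.
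2. If $\Psi\in\mathcal A_{2d}(N)$, then $\psi=\Psi(0,\cdot)\in\mathcal A_d(N)$. The second marginal of $\pi_\Psi$ is within $Ce^{-cN}$ of $\pi_\psi$ in total variation.

*Proof.* Apply (1.1) with $\rho=N$, using (b) and (c). In the first case the Fourier transforms to be compared are $\chi^2e^{(\psi+\psi')(it)}$ and $\chi e^{(\psi+\psi')(it)}$. In the second they are $\chi_{2d}(0,t)e^{\psi(it)}$ and $\chi_d(t)e^{\psi(it)}$, where the subscript indicates the dimension. In both cases they agree on a fixed ball around $0$ and have uniformly bounded support. Outside that ball they are $O(e^{-cN})$ by (d). ∎

## 3. The dyadic coupling

We replace the usual quantile coupling by the synchronous coupling of Langevin diffusions, which works in any dimension. Let $(Z_s)_{s\le0}$ be the stationary solution of $dZ=-Z\,ds+\sqrt2\,dB$ in $\mathbb R^d$, and put
$$\Theta=1+|Z_0|^2+\tfrac12\int_{-\infty}^0e^{s/2}|Z_s|^2\,ds.$$
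Jensen's inequality gives $\mathbb Ee^{\Theta/8}\le C$.

**Lemma 3.1.** Let $Q$ be smooth and compactly supported, with $\nabla^2Q\ge-\frac12I$ and $|\nabla Q(u)|\le\alpha+\beta|u|^2$. There is a measurable function $U$ of the path $Z$, with density proportional to $e^{-|u|^2/2-Q(u)}$, such that
$$|U-Z_0|\le2\alpha+2\beta\Theta.$$
If $Q$ depends measurably on a parameter, so does $U$.

*Proof.* Solve $D'=-D-\nabla Q(Z+D)$ on $[-T,0]$ with $D_{-T}=0$. Then $Z+D$ is the Langevin diffusion for the potential $|u|^2/2+Q$. By the Hessian bound, two such diffusions with the same noise approach each other at exponential rate $1/2$. For the same reason, $|D|'\le-\frac12|D|+|\nabla Q(Z)|$. In particular $D$ is bounded uniformly in $T$.

Hence $Z_0+D_0$ converges as $T\to\infty$ to a variable $U$ with the invariant law, and
$$|U-Z_0|\le\int_{-\infty}^0e^{s/2}|\nabla Q(Z_s)|\,ds.\qquad∎$$

**Proposition 3.2.** Let $m$ be large and $\psi_1,\dots,\psi_p\in\mathcal A_d(m)$. A sequence of independent $W_i\sim\pi_{\psi_i}$ can be coupled with a sequence of independent $H_i\sim N(0,\Sigma_{\psi_i})$ so that
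$$\mathbb P\Big(\max_{j\le p}\Big|\sum_{i\le j}(W_i-H_i)\Big|>Cm\Big)\le Cp^Ce^{-cm}.$$

*Proof.* By adding copies of $\psi_1$ we may assume $p=2^h$. For a dyadic interval $J\subset\{1,\dots,p\}$, put $N_J=m|J|$ and $\psi_J=\sum_{i\in J}\psi_i\in\mathcal A_d(N_J)$. Write $\Sigma_J,\pi_J,R_J$ for the associated objects. The eigenvalues of $\Sigma_J$ are comparable to $N_J$.

*One split.* Let $J',J''$ be the halves of $J$, and let $B_J=(\Sigma_{J'}^{-1}+\Sigma_{J''}^{-1})^{-1/2}$. Parametrize the pairs with sum $y$ by
$$w'=\Sigma_{J'}\Sigma_J^{-1}y+B_Ju,\qquad w''=\Sigma_{J''}\Sigma_J^{-1}y-B_Ju.\tag{3.1}$$
Then $w'\cdot\Sigma_{J'}^{-1}w'+w''\cdot\Sigma_{J''}^{-1}w''=y\cdot\Sigma_J^{-1}y+|u|^2$. So under $\pi_{J'}\otimes\pi_{J''}$, the conditional density of $u$ given $y$ is proportional to $e^{-|u|^2/2-Q_y(u)}$, where $Q_y(u)=R_{J'}(w')+R_{J''}(w'')$. By Lemma 2.1(a),
$$\nabla^2Q_y\ge-\tfrac12I,\qquad|\nabla Q_y(u)|\le CN_J^{-1/2}\big(1+|y|^2/N_J+|u|^2\big).$$

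Add a formal node $*$ whose only child is the root $J_0=\{1,\dots,p\}$. Set $N_*=2N_{J_0}$, $W_*=0$ and $B_*=\Sigma_{J_0}^{1/2}$. At this node use $w'=B_*u$ and $Q(u)=R_{J_0}(B_*u)$, which satisfies the same bounds.

*The construction.* Attach an independent copy of $(Z_s)$ to each non-leaf node $J$. Let $Z_J$ be its terminal value and $\Theta_J$ the associated functional. Starting from $*$, let $U_J$ be given by Lemma 3.1 with $y=W_J$, and define $W$ at the children by (3.1) with $u=U_J$. Define $H_J$ by the same recursion with $u=Z_J$. The errors $e_J=B_J(U_J-Z_J)$ satisfy
$$|e_J|\le C\big(\Theta_J+|W_J|^2/N_J\big).\tag{3.2}$$

The leaves $H_i$ are independent and have the required Gaussian laws. The splitting kernel for $W$ sends $\pi_{J'}*\pi_{J''}$ exactly to $\pi_{J'}\otimes\pi_{J''}$. By Lemma 2.2(1) and induction on the level, the law of $(W_J)$ on each level is within $Cpe^{-cm}$ of $\bigotimes\pi_J$. A final maximal coupling corrects the law of the leaves, so it suffices to bound the error for the variables just constructed.

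*The error.* For an ancestor $I$ of $J$, let $I_J$ be the child of $I$ that contains $J$. Iterating (3.1) gives
$$W_J=\sum_{I\supsetneq J}\pm\,\Sigma_J\Sigma_{I_J}^{-1}B_IU_I,\tag{3.3}$$
where $*$ counts as an ancestor and the sign is $+$ for a first child. The same formula holds for $H_J$ with $Z_I$ in place of $U_I$.

Sum these formulas over the leaves $i\le j$. The coefficient of $e_I$ is bounded by $C$, and it vanishes unless $I$ is an ancestor of $j$. Thus
$$\Big|\sum_{i\le j}(W_i-H_i)\Big|\le C\sum_{I\ni j}|e_I|,\tag{3.4}$$
where $\sum_{I\ni j}$ runs over the $h+1$ ancestors of $j$.

Consider the event on which $|W_J|^2\le mN_J$ for all $J$, and $\sum_{I\ni j}\Theta_I\le m$ for all $j$. By Lemma 2.1(b) and the independence of the $\Theta_I$, its complement has probability at most $Cp^2e^{-cm}+pC^{h+1}e^{-m/8}$. On this event, (3.2) gives $|e_I|\le Cm$. Substituting this into (3.3),
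$$\frac{|W_J|}{\sqrt{N_J}}\le C\sum_{I\supsetneq J}\sqrt{\frac{N_J}{N_I}}\,|Z_I|+\frac{Cm}{\sqrt{N_J}}.$$
Along the ancestors of $j$, the numbers $N_J\ge m$ double at each step. Young's convolution inequality therefore gives
$$\sum_{J\ni j}\frac{|W_J|^2}{N_J}\le C\sum_{I\ni j}|Z_I|^2+Cm^2\sum_{J\ni j}\frac1{N_J}\le Cm.$$
Now (3.2) and (3.4) finish the proof. ∎

## 4. Removing the dependence

### 4.1 Consequences of (S)

By (S1) and (S3), any product of consecutive operators $\mathcal L_{k,0}$ has norm at most $2M$. For $|z_k|\le1/M$,
$$\mathbb E\Big[\exp\sum_{a<k\le b}z_k\cdot X_k\,\Big|\,\mathcal F_a\Big]=\mathcal L_{a+1,z_{a+1}}\cdots\mathcal L_{b,z_b}1.$$
This holds for real $z_k$ by positivity, which gives integrability, and then for complex $z_k$.

In particular $|\mathbb EX_k|\le C$. Centering multiplies $\mathcal L_{k,z}$ by $e^{-z\cdot\mathbb EX_k}$ and preserves (S) with a larger $M$. So we assume $\mathbb EX_k=0$ in Sections 4–6. Chernoff's bound gives
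$$\mathbb P(|S_b-S_a|>Cm)\le e^{-m}\qquad(0\le b-a\le3m,\ m\ge1).\tag{4.1}$$

For $j<k$ and $g=\mathcal L_{k,w}1$, the covariance of $e^{z\cdot X_j}$ and $e^{w\cdot X_k}$ equals $\mathbb E\,\mathcal L_{j,z}(\mathbb E[g\mid\mathcal F_j]-\mathbb Eg)$. By (S3) and Cauchy's estimates in $(z,w)$,
$$\|\operatorname{Cov}(X_j,X_k)\|\le Ce^{-c|k-j|}.\tag{4.2}$$
Hence sums over disjoint intervals have uniformly bounded cross-covariances.

Set $\eta=1/(40M^3)$. By (S3) and (S2), we can fix an integer $L$ and then $\delta>0$ with the following property. For $|z|<\delta$, every product $\mathcal K=\mathcal L_{a+1,z}\cdots\mathcal L_{a+L,z}$ satisfies
$$\mathcal Kg=(\mathbb Eg)1+\mathcal Rg\quad\text{with}\quad\|\mathcal R\|\le\eta.\tag{4.3}$$
In particular $\|\mathcal K\|\le2M$.

**Lemma 4.1.** Let $a\ge0$ and $m>0$ be multiples of $L$ with $a+3m\le n$. There is a holomorphic function $\Phi$ on $\{|u|,|w|<\delta\}$, real at real points, with $\Phi(0,0)=0$, $|\Phi|\le m$ and
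$$e^{\Phi(u,w)}=\frac{\mathbb E\exp\big(u\cdot S_{a+2m}+w\cdot(S_{a+3m}-S_{a+2m})\big)}{\mathbb E\exp(u\cdot S_{a+m})}.$$
Moreover,
$$\Big\|\mathbb E\big[e^{u\cdot(S_{a+2m}-S_a)+w\cdot(S_{a+3m}-S_{a+2m})}\mid\mathcal F_a\big]-e^{\Phi(u,w)}\,\mathbb E\big[e^{u\cdot(S_{a+m}-S_a)}\mid\mathcal F_a\big]\Big\|_{L^1}\le Ce^{-cm}.\tag{4.4}$$

*Proof.* Let $\mathcal K_j$ be the product (4.3) over the times in $((j-1)L,jL]$, with $z=u$ if $jL\le a+2m$ and $z=w$ otherwise. Let $\mathcal R_j$ be its remainder. Define functionals $\ell_j$ on $\mathcal B_{jL}$ by
$$\ell_0=\mathbb E,\qquad\lambda_j=\ell_{j-1}(\mathcal K_j1),\qquad\ell_j=\lambda_j^{-1}\ell_{j-1}\mathcal K_j.$$
Suppose $\ell_{j-1}(1)=1$ and $\|\ell_{j-1}\|\le2$. Then $\ell_{j-1}\mathcal K_j=\mathbb E+\ell_{j-1}\mathcal R_j$. Consequently $|\lambda_j-1|\le1/5$, $\ell_j(1)=1$ and $\|\ell_j\|\le2$. By induction these bounds hold for all $j$.

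The product $\lambda_1\cdots\lambda_j=\mathbb E[\mathcal K_1\cdots\mathcal K_j1]$ is a Laplace transform. Hence each $\lambda_j$ is holomorphic in $(u,w)$ and positive at real points. The function
$$\Phi=\sum_{a+m<jL\le a+3m}\log\lambda_j$$
then satisfies the first assertions.

If $\ell_j(h)=0$, then $|\mathbb Eh|=|\ell_{j-1}(\mathcal R_jh)|\le2\eta\|h\|$. Therefore
$$\|\mathcal K_jh\|\le3M\eta\|h\|\quad\text{and}\quad\ell_{j-1}(\mathcal K_jh)=0.\tag{4.5}$$

Put $j_0=(a+m)/L$ and $g=\mathcal K_{j_0+1}\cdots\mathcal K_{(a+3m)/L}1$. Then $\ell_{j_0}(g)=e^\Phi$. So $h=g-e^\Phi1$ lies in $\ker\ell_{j_0}$, and $\|h\|\le3M^2(2M)^{2m/L}$. The difference in (4.4) is $\mathcal K_{a/L+1}\cdots\mathcal K_{j_0}h$. Applying (4.5) $m/L$ times bounds its norm by $3M^2(12M^3\eta)^{m/L}=3M^2(3/10)^{m/L}$. ∎

### 4.2 The replacement step

Now assume (V) as well, and let $m$ be a large multiple of $L$. Let $\xi_j$ be centered Gaussian vectors, independent of each other and of $\mathcal F_n$, with
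$$\operatorname{Cov}\xi_j=\frac m{2M}I+\sum_{k\le jm}\Gamma_k-\operatorname{Cov}S_{jm}=\frac m{2M}I+O(1).$$
Put $\tilde S_j=S_{jm}+\xi_j$. Suppose $n\ge3m$, and let $p$ be the largest integer with $(2p+1)m\le n$.

For $1\le i\le p$, let $\Phi_i$ be given by Lemma 4.1 with $a=(2i-2)m$. For small $s,t\in\mathbb C^d$, write $u=s+t$ and define
$$\Psi_i(s,t)=\Phi_i(u,t)+\tfrac12\big[s\cdot(\operatorname{Cov}\xi_{2i})s+t\cdot(\operatorname{Cov}\xi_{2i+1})t-u\cdot(\operatorname{Cov}\xi_{2i-1})u\big].$$
Thus
$$e^{\Psi_i(s,t)}=\frac{\mathbb E\exp(s\cdot\tilde S_{2i}+t\cdot\tilde S_{2i+1})}{\mathbb E\exp(u\cdot\tilde S_{2i-1})}.$$
The gradient of $\Psi_i$ at $0$ vanishes. By (V) and (4.2), its Hessian at $0$, as a quadratic form in real $(s,t)$, equals
$$\operatorname{Var}(s\cdot\tilde S_{2i}+t\cdot\tilde S_{2i+1})-\operatorname{Var}(u\cdot\tilde S_{2i-1})\ \ge\ \Big(\frac mM-C\Big)(|u|^2+|t|^2)-\frac m{2M}|u|^2.$$
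For large $m$ this is at least $cm(|s|^2+|t|^2)$. Hence $\Psi_i\in\mathcal A_{2d}(m)$, for some $K$ depending only on $d$ and $M$. For $\psi_i=\Psi_i(0,\cdot)$, the choice of $\operatorname{Cov}\xi_j$ gives exactly
$$\Sigma_{\psi_i}=\operatorname{Cov}\tilde S_{2i+1}-\operatorname{Cov}\tilde S_{2i-1}=\sum_{(2i-1)m<k\le(2i+1)m}\Gamma_k.\tag{4.6}$$

Let the pairs $(V_i,W_i)\sim\pi_{\Psi_i}$ be independent of each other, of $\mathcal F_n$ and of the $\xi_j$.

**Proposition 4.2.** For every $\mathcal F_0$-measurable random element $\zeta$ of a Polish space, the laws of
$$\big(\zeta,(\tilde S_{2i})_{1\le i\le p}\big)\quad\text{and}\quad\big(\zeta,(\tilde S_1+W_1+\dots+W_{i-1}+V_i)_{1\le i\le p}\big)$$
are within $Cpe^{-cm}$ in total variation.

*Proof.* Fix $j\le p$ and put $a=(2j-2)m$. Conditionally on $\mathcal F_a$, let $P_\omega$ be the density of $(\tilde S_{2j}-S_a,\tilde S_{2j+1}-S_a)$, and let $\nu_\omega$ be the law of $(\tilde S_{2j-1}-S_a,\tilde S_{2j-1}-S_a)$. We claim that
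$$\mathbb E\,d_{TV}(P_\omega,\nu_\omega*\pi_{\Psi_j})\le Ce^{-cm}.\tag{4.7}$$

Let $\gamma(s,t)$ be the characteristic function of $(\xi_{2j},\xi_{2j+1})$. Then $0<\gamma\le e^{-cm(|s|^2+|t|^2)}$. For real $s,t$ and $u=s+t$,
$$\hat P_\omega=\gamma\;\mathbb E\big[e^{iu\cdot(S_{a+2m}-S_a)+it\cdot(S_{a+3m}-S_{a+2m})}\mid\mathcal F_a\big],$$
$$\hat\nu_\omega\,\hat q_{\Psi_j}=\chi\,\gamma\;e^{\Phi_j(iu,it)}\,\mathbb E\big[e^{iu\cdot(S_{a+m}-S_a)}\mid\mathcal F_a\big].$$
In the second line, the characteristic function of $\xi_{2j-1}$ has cancelled the last term of $\Psi_j$.

By (4.4), the expected modulus of the difference is at most $(1-\chi)\gamma+Ce^{-cm}\chi$. Its integral over $(s,t)$ is at most $Ce^{-cm}$. Apply (1.1) with $p=q=P_\omega$, $p'=\nu_\omega*\pi_{\Psi_j}$, $q'=\nu_\omega*q_{\Psi_j}$ and $\rho=Cm$. Using (4.1) and Lemma 2.1(c), we obtain (4.7).

For $0\le j\le p$, define the hybrid vector
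$$\mathbf H_j=\Big(\zeta,\ \tilde S_2,\tilde S_4,\dots,\tilde S_{2j},\ \big(\tilde S_{2j+1}+W_{j+1}+\dots+W_{i-1}+V_i\big)_{j<i\le p}\Big).$$
The two vectors in the statement are $\mathbf H_p$ and $\mathbf H_0$.

Condition on $\mathcal F_{(2j-2)m}$, on $\xi_2,\xi_4,\dots,\xi_{2j-2}$, and on $(V_i,W_i)_{i>j}$. Then $\mathbf H_j$ is a fixed function of $(\tilde S_{2j},\tilde S_{2j+1})$, and $\mathbf H_{j-1}$ is the same function of $(\tilde S_{2j-1}+V_j,\tilde S_{2j-1}+W_j)$. Up to a common translation, these pairs have conditional laws $P_\omega$ and $\nu_\omega*\pi_{\Psi_j}$. By (4.7), the laws of $\mathbf H_j$ and $\mathbf H_{j-1}$ are within $Ce^{-cm}$. Summing over $j$ completes the proof. ∎

## 5. Proofs of Theorems A and B

Write $S_k^G=G_1+\dots+G_k$.

**Proposition 5.1.** Assume (S) and (V). Let $n\ge2$, $x\ge\log n$, and let $\zeta$ be as in Proposition 4.2. There is a sequence of independent $G_k\sim N(0,\Gamma_k)$, independent of $\zeta$, such that
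$$\mathbb P\Big(\max_{k\le n}|S_k-S_k^G|>C_1x\Big)\le e^{-x},$$
where $C_1$ depends only on $d$ and $M$.

*Proof.* Let $m$ be the least multiple of $L$ exceeding $C'x$, with $C'$ large. If $n<3m$, take the $G_k$ independent of everything else and use (4.1) and Gaussian tail bounds.

Otherwise, Lemma 2.2(2), Proposition 3.2 and (4.6) give a coupling of $(V_i,W_i)_i$ with $(G_k)_k$ such that
$$\max_{i\le p}\big|W_1+\dots+W_i-(S^G_{(2i+1)m}-S^G_m)\big|\le Cm$$
outside an event of probability $Cn^Ce^{-cm}$. Take these variables independent of a copy $(\zeta,\tilde S_1')$ of $(\zeta,\tilde S_1)$.

By Proposition 4.2 and a maximal coupling conditional on $\zeta$, we can glue this system to $(\zeta,X,\xi)$, keeping $\zeta$ the same, so that
$$S_{2im}+\xi_{2i}=\tilde S_1'+W_1+\dots+W_{i-1}+V_i\qquad(1\le i\le p)$$
outside an event of probability $Cne^{-cm}$. The sequence $(G_k)$ remains independent of $\zeta$.

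The variables $\tilde S_1'$, $\xi_{2i}$, $V_i$, and all increments of $S$ and $S^G$ over at most $3m$ steps, are bounded by $Cm$ outside an event of probability $Cn^2e^{-cm}$. This follows from (4.1), Lemma 2.1(b) and Gaussian tail bounds. Every $k\le n$ lies in $[2im,2im+3m]$ for some $0\le i\le p$. Therefore $\max_k|S_k-S_k^G|\le Cm$ outside an event of probability $Cn^Ce^{-cm}$. For large $C'$ this is at most $e^{-x}$. ∎

**Proof of Theorem B.** Let $n_0=0$ and $n_j=2^{2^j}$ for $j\geq1$. Apply Proposition 5.1 to the block $(n_{j-1},n_j]$ with $x=\log n_j$. In the forward case take $\zeta_j=(X_k)_{k\le n_{j-1}}$. In the backward case reverse the block, which at most doubles the error, and take $\zeta_j=(X_k)_{k>n_j}$.

Realize the Gaussian vector $G^{(j)}$ of block $j$ as a measurable function of $\zeta_j$, the $X_k$ in the block, and a uniform variable $U_j$. Take the $U_j$ independent of each other and of $X$.

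In the forward case, $G^{(j)}$ is independent of $(\zeta_j,(U_i)_{i<j})$, which determines all $G^{(i)}$ with $i<j$. In the backward case the same holds with $i>j$. In both cases the $G^{(j)}$ are therefore mutually independent.

By Borel–Cantelli, the maximal error in block $j$ is $O(\log n_j)$ a.s. For $n_{j-1}<n\le n_j$ and $j\ge2$, we have $\sum_{i\le j}\log n_i\le4\log n$. ∎

**Proof of Theorem A.** The coupling in Proposition 5.1 depends on $x$. We remove this dependence by duality and Gaussian isoperimetry.

Give $(\mathbb R^d)^n$ the norm $\|y\|=\max_k|y_k|$, and write $A^\rho=A+\{\|y\|\le\rho\}$. Let $\nu$ and $\gamma$ be the laws of $(S_k)$ and $(S_k^G)$. For open $A$ and $x\ge\log n$, Proposition 5.1 gives
$$\nu(A)\le\gamma(A^{C_1x})+e^{-x}.$$

Let $\mathsf N$ be the standard normal distribution function, and let $p\in(0,1)$. The Cameron–Martin ball of $\gamma$ of radius $h=(Mn)^{-1/2}$ lies in the unit ball. By Borell's inequality [Bo], $\gamma(A^{C_1x+1})\le p$ implies
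$$\gamma(A^{C_1x})\le\mathsf N(\mathsf N^{-1}(p)-h)\le p-ch\,p(1-p).$$
The last inequality holds because the derivative of $\log(\mathsf N/(1-\mathsf N))$ is bounded below by a positive constant. Choosing $x=\log\big(C_2n/(p(1-p))\big)$ with $C_2$ large, we get
$$\gamma(A^{\rho(p)})\le p\ \Longrightarrow\ \nu(A)\le p,\qquad\text{where}\quad\rho(p)=1+C_1\log\frac{C_2n}{p(1-p)}.\tag{5.1}$$

Put $\lambda=1/(2C_1)$. By Kantorovich duality [Vi, Theorem 5.10], the minimum of $\mathbb Ee^{\lambda\|S-S^G\|}$ over all couplings equals $\sup\{\nu(f)-\gamma(g)\}$. The supremum is over bounded continuous $f,g$ with $f(s)-g(y)\le e^{\lambda\|s-y\|}$.

For such a pair, let $g^*(p)=\inf\{t:\gamma(g>t)\le p\}$, and define $f^*$ in the same way under $\nu$. The set $A=\{f>g^*(p)+e^{\lambda\rho(p)}\}$ satisfies $A^{\rho(p)}\subset\{g>g^*(p)\}$. By (5.1), $f^*(p)\le g^*(p)+e^{\lambda\rho(p)}$. Integrating over $p$,
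$$\nu(f)-\gamma(g)\le e^\lambda\int_0^1\Big(\frac{C_2n}{p(1-p)}\Big)^{1/2}dp\le C\sqrt n.\qquad∎$$

## 6. Proof of Theorem C

By (4.2),
$$\operatorname{Var}(S_b-S_a)=V_b-V_a+O(1).\tag{6.1}$$
So $V_{k+1}\le V_k+C$, and $V_b\ge V_a-C$ for $b\ge a$. Fix a large constant $A$ and let $k_j=\min\{k:V_k\ge Aj\}$. These times increase strictly, and $V_k=Aj+O(1)$ for $k_j\le k\le k_{j+1}$.

The block sums $S_{k_j}-S_{k_{j-1}}$ satisfy (V) with $\Gamma_j=A$, and they inherit (S1) and (S3). We must check (S2) uniformly in the length of the block. Relabel one block as $X_1,\dots,X_N$, reversing it in the backward case. All sums over subintervals of the block have variance at most $C$.

Let $a<k\le l$. Apply (S3) to $\mathbb E[e^{zX_k+wX_l}\mid\mathcal F_{k-1}]$, which has bounded norm, and use Cauchy's formula. This gives
$$\|\mathbb E[X_kX_l\mid\mathcal F_a]-\mathbb EX_kX_l\|_\infty\le Ce^{-c(k-a)}.$$
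In the same way $\|\mathbb E[X_l\mid\mathcal F_k]\|_\infty\le Ce^{-c(l-k)}$, so the left side is also at most $Ce^{-c(l-k)}$. Summing over $k$ and $l$ gives $\mathbb E[(S_N-S_a)^2\mid\mathcal F_a]\le C$.

The martingale $\mathbb E[S_N\mid\mathcal F_k]=S_k+O(1)$ thus has bounded increments and bounded BMO norm. The John–Nirenberg inequality for martingales gives
$$\mathbb E\exp\big(c\max_{k\le N}|S_k|\big)\le C.\tag{6.2}$$

Let $g\in\mathcal B_N$ with $\|g\|\le1$, and let $z$ be small. Put
$$g_k(z)=\mathbb E[e^{z(S_N-S_k)}g\mid\mathcal F_k],\qquad\Delta_k=g_k(z)-g_k(0).$$
By (6.2), $|\mathbb E\Delta_k|\le C|z|$. If $\mathcal K_z$ is the product (4.3) ending at time $k$, then
$$\Delta_{k-L}=\mathcal K_z\Delta_k+(\mathcal K_z-\mathcal K_0)g_k(0).$$
Since $\|g_k(0)\|\le2M$, this yields $\|\Delta_{k-L}\|\le\eta\|\Delta_k\|+C|z|$. Also $\|\Delta_k\|\le C|z|$ for $k>N-L$. Hence $\|\Delta_0\|\le C|z|$, which is (S2).

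Theorem B now gives $S_{k_j}=B(Aj)+O(\log j)$ a.s. By (6.2) and Borel–Cantelli, the oscillation of $S$ within block $j$ is $O(\log j)$. The same is true of the oscillation of $B$ over $Aj+O(1)$. ∎

## 7. The homogeneous case and Theorem D

Consider either of the following settings.

- **Markov.** Given the past, the law of $(X_k,Y_k)$ is a fixed kernel evaluated at $Y_{k-1}$. Put $P_zg(y)=\mathbb E_y[e^{z\cdot X_1}g(Y_1)]$.
- **Dynamical.** $T$ preserves a probability measure and has transfer operator $P$. Put $Y_k=T^k$, $X_k=\varphi\circ T^{k-1}$ and $P_zg=P(e^{z\cdot\varphi}g)$.

**Proposition 7.1.** Let $\mathcal B\ni1$ be a Banach space of functions with $\sup_k\mathbb E|g(Y_k)|\le C\|g\|$. Suppose that, for $z$ near $0$, the variables defining $P_z$ are integrable along the process and $z\mapsto P_z$ is a holomorphic family of operators on $\mathcal B$. Suppose also that $\|P_0^ng-\pi(g)1\|\le Ce^{-cn}\|g\|$ for a bounded functional $\pi$.

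Then $\mathfrak m=\lim\mathbb ES_n/n$ and $\Sigma=\lim\operatorname{Cov}(S_n)/n$ exist, and
$$S_n=n\mathfrak m+B(n)+O(\log n)\quad\text{a.s.}$$
for a Brownian motion $B$ with covariance $\Sigma$.

*Proof.* Let $\mathcal B_k=\{g(Y_k):g\in\mathcal B\}$, with a fixed multiple of the quotient norm. In the Markov case (S) holds forwards. In the dynamical case it holds backwards, with $\mathcal F_k=\sigma(T^k)$.

Analytic perturbation of the simple eigenvalue $1$ gives a holomorphic $\Lambda$ near $0$ such that
$$\log\mathbb Ee^{z\cdot(S_b-S_a)}=(b-a)\Lambda(z)+O(1),\tag{7.1}$$
uniformly in $a$, $b$ and $z$. By Cauchy's estimates, $\mathbb ES_n=n\mathfrak m+O(1)$ and $\operatorname{Cov}(S_b-S_a)=(b-a)\Sigma+O(1)$. We may assume $\mathfrak m=0$. Theorem B applies to the projection of $S_n$ onto the range of $\Sigma$.

If $e\in\ker\Sigma$, then $e\cdot S_n$ is bounded in $L^2$. So $|\mathbb E\exp(it\,e\cdot S_n)-1|\le1/2$ for all $n$ and all small real $t$. By (7.1), $\Lambda(ite)=0$ for such $t$, and hence $\Lambda(ze)=0$ for small complex $z$. Thus $e\cdot S_n$ has uniformly bounded exponential moments, and it is $O(\log n)$ a.s. ∎

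**Proof of Theorem D.** For part 2, let $Y_k$ be the direction of $A_k\cdots A_1x$, and let $X_k$ be the increment of $\log|A_k\cdots A_1x|$. Le Page's theorem [BL, Chapter V] states that $P_z$ is holomorphic and that $P_0^n$ converges exponentially fast on a space of Hölder functions on projective space. So Proposition 7.1 applies.

For part 1, the map has a full-branch Gibbs–Markov induced map $T^r$ on a base $Y$, and $r$ has an exponential moment. It is a factor of the Young tower $\Delta=\{(y,\ell):0\le\ell<r(y)\}$. Equip $Y$ with the metric $\vartheta^{s(y,y')}$, where $s$ is the separation time of the induced map. For $\vartheta<1$ close to $1$, the lift of $\varphi$ has uniformly bounded Lipschitz norms on the cells $a\times\{\ell\}$, where $a$ runs over the partition of $Y$. For small $\varepsilon>0$, let $\mathcal B\subset L^1$ be the space with norm
$$\|g\|=\sup_{a,\ell}e^{-\varepsilon\ell}\|g|_{a\times\{\ell\}}\|_{\rm Lip}.$$
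The operator $P$ and multiplication by the components of $\varphi$ are bounded on $\mathcal B$, so $P_z$ is entire.

If $\gcd r=1$, the bound $\|P^ng-\int g\|\le Ce^{-cn}\|g\|$ is the classical spectral gap for towers with exponential tails [Y]. We recall how it follows, for this norm, from operator renewal theory [Sar, G1]. The generating function of $1_YP^n1_Y$ on $\mathrm{Lip}(Y)$ extends beyond the unit circle, with only a simple pole at $1$. So these operators converge exponentially fast.

Now let $\int g=0$. The part of $g$ that first reaches the base at time $j$ has Lipschitz norm $O(e^{-cj}\|g\|)$ there. Hence $P^ng$ is $O(e^{-cn}\|g\|)$ on the base. On a level $\ell\le n$, $P^ng$ is a copy of $P^{n-\ell}g$ on the base, and on higher levels it is a shift of $g$. The weights $e^{-\varepsilon\ell}$ then give the bound, and Proposition 7.1 applies.

If $\gcd r=q>1$, apply this to the $q$-th power of the tower map on the levels divisible by $q$, with observable $\sum_{k<q}\varphi\circ T^k$. Each of the other residue classes of levels, with its normalized measure, is mapped onto this one in fewer than $q$ steps. This changes the Birkhoff sums by $O(1)$. ∎

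The proof uses only that the observable on the tower is bounded and uniformly Lipschitz on cells. Sinai's coboundary reduction [MN] changes Birkhoff sums by $O(1)$ and produces such an observable. So part 1 also holds for invertible systems modelled by Young's towers [Y] with exponential tails, including Axiom A attractors, dispersing billiard maps and Hénon maps with Benedicks–Carleson parameters.

## 8. Proof of Theorem E

Assume $\mu(f)=0$, and let $\gamma\le1$ be the Hölder exponent of $f$. Put $w(x)=1+|x|$ and $\varrho(x,y)=1\wedge|x-y|^\gamma$. Let $\mathcal B$ be the space with norm
$$\|g\|=\sup_x\frac{|g(x)|}{w(x)}+\sup_{x\ne y}\frac{|g(x)-g(y)|}{\varrho(x,y)(w(x)+w(y))}.$$
Let $n_k=\min\{n:t_n\ge k\}$ and $X_k=A_{n_k}-A_{n_{k-1}}$, so that $|X_k|\le2\|f\|_\infty$. Let $\mathcal B_k=\{g(\bar Y_{n_k}):g\in\mathcal B\}$, with a fixed multiple of the quotient norm.

*Verification of (S).* Let $U^x,U^y$ be the states of two coupled trajectories after an elapsed time $t$. By (N1) and (N2),
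$$\|w(U^x)\|_2\le C(1+e^{-\alpha t}|x|),\qquad\|\varrho(U^x,U^y)\|_2\le C\big(1\wedge(e^{-\alpha t}|x-y|)^\gamma\big).\tag{8.1}$$
The first bound gives (S1). The block sums started from $x$ and $y$ differ by at most $C\varrho(x,y)$ in $L^2$. By Cauchy–Schwarz and (8.1), the operator $g\mapsto\mathbb E[X_k^jg(\bar Y_{n_k})\mid\bar Y_{n_{k-1}}=\cdot\,]$ has norm at most $C^{j+1}$ on $\mathcal B$. Summing the exponential series gives (S2).

For $h(x)=\mathbb Eg(U^x)$, the same estimates give
$$\begin{aligned}|h(x)-h(y)|&\le C\|g\|\big(1\wedge(e^{-\alpha t}|x-y|)^\gamma\big)\big(1+e^{-\alpha t}(|x|+|y|)\big)\\&\le C\|g\|\,e^{-\alpha\gamma t/2}\varrho(x,y)(w(x)+w(y)).\end{aligned}$$
In the last step the decay comes from the first factor if $|x-y|\le e^{\alpha t/2}$, and from the second factor otherwise. Hence $\|h-h(0)\|\le Ce^{-ct}\|g\|$, which gives (S3).

*The exact process.* The same computation verifies the hypotheses of Proposition 7.1 for the increments $I(k)-I(k-1)$. This proves the assertion about $I(t)$. It also gives $|\mathbb Ef(Y(t))|\le Ce^{-ct}$ and, for integers $a<b$,
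$$\operatorname{Var}(I(b)-I(a))=v^2(b-a)+O(1).$$

*Verification of (V).* By (N3) and $\tau_n\to0$, the bounded variables $X_k-(I(k)-I(k-1))$ tend to $0$ in $L^2$. Put $V_k=\operatorname{Var}A_{n_k}$. Formula (6.1) uses only (S). It shows that for each fixed $\ell$,
$$\limsup_{a\to\infty}|V_{a+\ell}-V_a-v^2\ell|\le C,$$
with $C$ independent of $\ell$. Hence $V_k\sim v^2k$.

Fix a large $\ell$, and put $\Gamma_k=(V_{j\ell}-V_{(j-1)\ell})/\ell$ for $(j-1)\ell<k\le j\ell$. All but finitely many of these numbers lie in $[v^2/2,2v^2]$. Replace the exceptions by $v^2$. Then (V) holds, and $\sum_{j\le k}\Gamma_j=V_k+O(1)$.

For $n_k\le n<n_{k+1}$ we have $A_n=A_{n_k}+O(1)$. We also have $\operatorname{Var}A_n=V_k+O(1)$, by (4.2) applied to the sequence $X_1,\dots,X_k,A_n-A_{n_k}$. Theorem B now proves part 1. Part 2 follows from the Brownian LIL, because the times $\operatorname{Var}A_n$ have bounded gaps.

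*Part 3.* For $1/(1+2a)\le\theta\le1$,
$$|\mathbb EA_n|\le C\sum_k\tau_ke^{-ct_k}+C\sum_{k\le n}k^{-\theta(1+a)}=O(\sqrt{t_n}).$$
So $b=0$.

For sharpness, take $dY=-Y\,dt+\sqrt2\,dW$ with $Y(0)=0$, the observable $f=\cos$, and the Euler scheme with $\tau_n=n^{-\theta}$. Conditions (N1) and (N2) are immediate. The $L^2$ error at the grid points satisfies $\epsilon_n\le(1-\tau_n)\epsilon_{n-1}+C\tau_n^{3/2}$, which gives (N3). The stationary autocovariance of $f$ is $e^{-1}(\cosh(e^{-t})-1)>0$, so $v>0$.

Here $\bar Y_n\sim N(0,1+\omega_n)$, where $\omega_1=1$ and $\omega_n=(1-\tau_n)^2\omega_{n-1}+\tau_n^2$. Since $0\le\tau_n^{-1}-\tau_{n-1}^{-1}\le1$, induction gives $\tau_n/2\le\omega_n\le\tau_n$. Hence
$$\mathbb E\cos\bar Y_n-\mu(\cos)=e^{-1/2}(e^{-\omega_n/2}-1)\asymp-\tau_n,$$
so the weak order is $a=1$. For $\theta<1/3$ we get $\mathbb EA_n\asymp-n^{1-2\theta}$, while $\sqrt{t_n}\asymp n^{(1-\theta)/2}$. Thus $b=-\infty$, and the LIL fails. ∎
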